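# Exponential relaxation for the kinetic Fokker–Planck equation of fermions and bosons with arbitrary initial data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove exponential convergence to equilibrium for the spatially inhomogeneous Fokker–Planck equation of fermions and bosons. We assume no pointwise bounds by equilibria, no regularity and no smallness. One finite moment of any positive order suffices, and the constants depend on the datum only through its mass. The result is global in time for fermions in every dimension and for bosons in dimensions one and two. For three-dimensional bosons of subcritical mass it holds past any blow-up. For supercritical mass in dimension three we prove finite-time blow-up and convergence to a spatially uniform condensate.

## 1. Introduction

Let $\Omega=\mathbb T^d\times\mathbb R^d$, with $|\mathbb T^d|=1$ and $z=(x,p)$. We study
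$$\partial_tf+p\cdot\nabla_xh(f)=\operatorname{div}_p\big(\nabla_pf+p\,h(f)\big),\qquad h(s)=s(1+\kappa s),\tag{1}$$
where $\kappa=-1$ for fermions and $\kappa=1$ for bosons. A datum is *admissible* if $0\le f_0\in L^1(\Omega)$ and, for fermions, $f_0\le1$.

Put $M=e^{-|p|^2/2}$. The equilibria are $F_\beta=\beta M/(1-\kappa\beta M)$ with $0<\beta<\beta_c$, where $\beta_c=\infty$ for fermions and $\beta_c=1$ for bosons. Their masses fill an interval $(0,m_c)$, and $m_c<\infty$ only for bosons with $d\ge3$. We write $F=F_{\beta_\infty}$ for the equilibrium of mass $m=\int f_0$, and
$$\|u\|_{1,k}=\int_\Omega\langle p\rangle^k|u|,\qquad \|u\|_M^2=\int_\Omega \frac{u^2}{M},\qquad \langle p\rangle=(1+|p|^2)^{1/2}.$$

### Known results

Neumann and Sparber [2] proved existence and exponential decay near equilibrium. The best large-data decay result I know of for (1) is that of Arnold, Pirner and Toshpulatov [1]. They take $F_{\beta_-}\le f_0\le F_{\beta_+}$ and *assume* a global weak solution with $\nabla_xf,\nabla_pf\in L^2_{loc}([0,\infty);L^1\cap L^2)$. They then prove exponential decay in $\|\cdot\|_M$, with constants depending on $\beta_\pm$.

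Toshpulatov [3] has since constructed unique $BV$ entropy solutions for fermions on $\mathbb R^{2d}$, for regular data with a moment of order above $2d$. Hyun [4] proved well-posedness for a variant with linear transport. Carrillo, Koo and Song [5] proved decay for a related porous-medium model, conditionally on macroscopic bounds.

More is known for spatially homogeneous solutions. See [6] for $d=1$, [7, 8] for fermions, and [9] for bosons in $d=2$, where the exponential rate is proved for radial data. For bosons in $d=3$, Toscani [10] proved blow-up for certain data. Hopf [11] continued solutions past blow-up by truncating $h$, and proved convergence in the isotropic case.

### New results

Section 2 defines entropy solutions and proves the following facts.

- For fermions, every admissible datum has a unique global entropy solution $S_tf_0$.
- For bosons, every bounded admissible datum has a unique entropy solution up to its $L^\infty$ blow-up time $T^*\in(0,\infty]$.
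- For bosons, in the spirit of [11], let $h_n(s)=s(1+s)$ for $s\le n$ and $h_n(s)=(2n+1)s-n^2$ for $s\ge n$. Equation (1) with $h_n$ generates an $L^1$-contraction semigroup $S^n_t$ on all admissible data. For $t<T^*$ and large $n$, $S^n_tf_0$ is the entropy solution of (1).
- For bosons with $d\le2$, we have $T^*=\infty$ whenever $f_0/M$ is bounded. The limit $S_t=\lim_nS_t^n$ is the unique $L^1$-continuous extension of the flow to all admissible data.

**Theorem 1.** Let $k>0$ and $0<m<m_c$. There are $C,\lambda,n_0>0$, depending only on $\kappa,d,k,m$, such that every admissible $f_0$ of mass $m$ satisfies
$$\|f(t)-F\|_{1,k}\le Ce^{-\lambda t}\|f_0-F\|_{1,k}\tag{2}$$
in each of the following cases.

- (a) Fermions, any $d$: $f(t)=S_tf_0$ and $t\ge0$.
- (b) Bosons, $d\le2$: $f(t)=S_tf_0$ and $t\ge0$.
- (c) Bosons, $d\le3$: $f(t)=S^n_tf_0$, $n\ge n_0$ and $t\ge0$. Hence (2) holds, in weighted total variation, for every measure that is a narrow limit point of $S^n_tf_0$ as $n\to\infty$.
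- (d) Bosons, any $d$: $f$ is the entropy solution and $t<T^*$.

The next theorem contains the decay estimate of [1]. It removes the existence assumption, the regularity assumption and the lower bound.

**Theorem 2.** If $0\le f_0\le F_{\beta_+}$ with $\beta_+<\beta_c$, the entropy solution is global and
$$\|f(t)-F\|_M\le Ce^{-\lambda t}\|f_0-F\|_M,$$
with $C,\lambda>0$ depending only on $\kappa,d,\beta_+$.

**Corollary 3.** In cases (a) and (b), $S_tf_0\to F$ in $L^1$ for every admissible datum. If $\|f_0\|_{1,2}<\infty$, the relative entropy decays exponentially. For fermions, the $L^1$ convergence is exponential **if and only if** $\|f_0\|_{1,k}<\infty$ for some $k>0$.

**Theorem 4.** Consider bosons in $d=3$ and an admissible $f_0$ of mass $m\ge m_c$. As $t,n\to\infty$ jointly,
$$S^n_tf_0\longrightarrow F_1+(m-m_c)\,\mathrm dx\otimes\delta_{p=0}\quad\text{narrowly},\qquad F_1=\frac M{1-M}.$$
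If $m>m_c$ and $f_0$ is bounded, then $T^*<\infty$.

The last assertion proves, for $d=3$, the blow-up conjecture recalled in [1]. I do not claim uniqueness of the continuation in $d=3$, and I prove nothing after blow-up in $d\ge4$.

To prove Theorem 1 we show that a fixed fraction of $f-F$ lies at bounded momentum and bounded amplitude, and that this fraction cancels. There are two obstacles. For fermions the confining drift vanishes where $f=1$. For bosons mass may concentrate at $p=0$. Sections 4–6 deal with these.

## 2. Entropy solutions

We use the kinetic formulation of Lions–Perthame–Tadmor and Chen–Perthame [12]. Let $V=(p,-p)$, so that $\operatorname{div}V=-d$ and (1) reads $\partial_tf+\operatorname{div}(Vh(f))=\Delta_pf$. The mobility $h$ may also be $h_n$.

An *entropy solution* is a function $f\in C([0,T);L^1)$ with admissible values, bounded on compact time intervals, with $\nabla_pf\in L^2_{loc}$, such that $\chi=1_{\xi<f}$ and $\nu=-\partial_\xi\chi$ satisfy
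$$\mathcal K\chi:=\partial_t\chi+h'(\xi)V\cdot\nabla_z\chi-\Delta_p\chi=d\,h(\xi)\nu+\partial_\xi\mathfrak m,\qquad \mathfrak m=|\nabla_pf|^2\nu+\mathfrak m_0 .\tag{3}$$
Here $\mathfrak m_0\ge0$ is a Radon measure, carried on each compact time interval by $0\le\xi\le\sup f$.

With $J=\nabla_pf+p\,h(f)$ and $\nabla_p\chi=\nabla_pf\,\nu$, equation (3) is equivalent to
$$\partial_t\chi+h'(\xi)p\cdot\nabla_x\chi=\operatorname{div}_p(J\nu)+\partial_\xi\big(J\cdot\nabla_pf\,\nu+\mathfrak m_0\big).\tag{4}$$
For smooth $\eta$ and $q'=\eta'h'$ it gives
$$\partial_t\eta(f)+V\cdot\nabla q(f)-\Delta_p\eta(f)=d\,h(f)\eta'(f)-\int\eta''(\xi)\,\mathfrak m(\mathrm d\xi).\tag{5}$$
In particular $f$ is a weak solution. The solutions considered in [1] are bounded and have $\nabla_zf\in L^2_{loc}$. By the chain rule they are entropy solutions with $\mathfrak m_0=0$.

**Lemma 5.** Let $f$ be an entropy solution. Let $g$ be an entropy solution or a smooth bounded supersolution. Put $e=(f-g)_+$ and $a=\frac{h(f)-h(g)}{f-g}$. Then
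$$\partial_te+\operatorname{div}(aVe)\le\Delta_pe .\tag{6}$$

*Proof.* We use Kruzhkov's doubling of variables. Let $\eta$ be smooth, even and convex, with $|\eta'|\le1$, and put $W=\eta(f(t,z)-g(t',z'))$. Add (5) for $f$ and for $g$, and use
$$-(\Delta_p+\Delta_{p'})W+\eta''\big(|\nabla_pf|^2+|\nabla_{p'}g|^2\big)=-(\nabla_p+\nabla_{p'})^2W+\eta''|\nabla_pf-\nabla_{p'}g|^2 .$$
Let $\eta\to|\cdot|$ and put $Q=\operatorname{sgn}(f-g)(h(f)-h(g))$. We obtain
$$\big(\partial_t+\partial_{t'}-(\nabla_p+\nabla_{p'})^2\big)|f-g|+\big(V(z)\cdot\nabla_z+V(z')\cdot\nabla_{z'}\big)Q\le d\,Q .$$

Test this with $\varphi(t,z)\rho_\varepsilon(t-t',z-z')$, where $\rho_\varepsilon$ is a mollifier. The kernel $(V(z)-V(z'))\cdot\nabla\rho_\varepsilon$ is bounded in $L^1$ and has integral $d$. The limit is therefore
$$\partial_t|f-g|+\operatorname{div}(VQ)\le\Delta_p|f-g|.$$
Adding the equation for $f-g$ gives (6). If $g$ has a source $\sigma\ge0$, the last inequality gains at most $\sigma$, while the equation for $f-g$ gains $-\sigma$. ∎

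Since $a$ is bounded on compact time intervals, cutoffs $\zeta(p/R)$ can be removed. This gives comparison, $L^1$-contraction and uniqueness. Mass conservation follows from the weak formulation in the same way.

The weights $\langle p\rangle^k/(1+\varepsilon\langle p\rangle^k)$ and Gronwall's lemma show that $\|e\|_{1,k}$ stays finite if it is finite initially. In that case
$$\frac{\mathrm d}{\mathrm dt}\int\varphi e\le\int(\Delta\varphi-a\,p\cdot\nabla\varphi)\,e\tag{7}$$
for $C^2$ weights $\varphi(p)\ge0$ with $\varphi+\langle p\rangle|\nabla\varphi|+|\Delta\varphi|\le C\langle p\rangle^k$.

A key observation is that $V$ annihilates functions of $x+p$. Put
$$\mathcal Yu(y)=\int u(y-p,p)\,\mathrm dp .$$
Testing with functions of $(t,x+p)$ shows that $\mathcal Yf$ solves the heat equation on $\mathbb T^d$ and that $\mathcal Ye$ is a subsolution. Hence
$$\|\mathcal Ye(t)\|_\infty\le C_d\|e(0)\|_1\qquad(t\ge1).\tag{8}$$

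**Existence.** Let $h$ be the fermionic mobility or $h_n$, and first let $f_0\in C_c^\infty$ be admissible. Take a radially nonincreasing cutoff $\zeta$, equal to $1$ near $0$, and solve the uniformly parabolic problem
$$\partial_tf+\operatorname{div}\big(\zeta(\varepsilon p)Vh(f)\big)=\Delta_pf+\varepsilon\Delta_xf.$$
The following bounds hold on bounded time intervals, uniformly in $\varepsilon$.

- The maximum principle gives $0\le f\le K(t)$, where $K'=d\,h(K)$ and $K(0)=\|f_0\|_\infty$.
- $L^1$-contraction and translation invariance in $(t,x)$ bound $\|\partial_tf\|_1+\|\nabla_xf\|_1$.
- Testing with $f$ bounds $\iint(|\nabla_pf|^2+\varepsilon|\nabla_xf|^2)$ in terms of $\|f_0\|_1$ and $\|f_0\|_\infty$.
- Testing with $|p|^2$ bounds the second moment.

So a subsequence converges in $C([0,T];L^1)$. The limit satisfies (3), with $\mathfrak m_0\ge0$ by weak lower semicontinuity. Contraction and the same limiting argument cover all bounded admissible data. Finally $S^n_t$ extends to unbounded data by continuity.

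A solution for $h_n$ solves the bosonic equation (1) as long as it stays below $n$. This gives the maximal solution on $[0,T^*)$.

**Lemma 6.** For bosons with $d\le2$ and $f_0\le C_0M$, we have $S^n_tf_0\le CM$ for all $t\ge0$ and all large $n$, with $C=C(C_0)$.

*Proof.* We use the Hopf–Cole transform of [9]. Let $r=|p|$. Let $g=M\phi$ solve the linear Fokker–Planck equation in $\mathbb R^2$ with $\phi(0)=Ke^{(K+1)\min(r,R)^2/2}$. By Mehler's formula, $\phi$ remains radially nondecreasing and bounded by $\sup\phi(0)$. Put
$$Z=1+\int_0^rg(t,s)\,s\,\mathrm ds,\qquad G=\frac gZ,\qquad j=G_r+rG(1+G)=\frac{M\phi_r}{Z}\ge0 .$$
Then $\partial_t\log Z=rj$, so $G_t=j_r+j/r$. Thus $G(t,|p|)\le CM$ is a solution if $d=2$ and a supersolution if $d=1$.

Initially $G=K$ for $r\le R$, and $G\ge\frac K{1+K}e^{R^2/2}M$ for $r\ge R$. Take $K,R$ large and apply Lemma 5. ∎

Such data are dense in the admissible class, and all $S^n_t$ are contractions. So $S_t=\lim_nS^n_t$ exists for $d\le2$, as claimed.

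**Conventions for Sections 3–7.** The mobility is the fermionic one or $h_n$, with $n$ so large that the equilibria used lie below $n$. The function $f$ is an entropy solution of mass $m<m_c$, and
$$w=f-F,\qquad \delta(t)=\|w(t)\|_1,\qquad N(t)=\|w(t)\|_{1,k}.$$
The function $\delta$ is nonincreasing, $\delta\le2m$, and $\|w_\pm\|_1=\delta/2$. Constants never depend on $n$.

## 3. Dissipation and proof of Theorem 2

Let $b(p,\xi)=\xi/(M(1+\kappa\xi))$ and write $b=b(p,f)$. Let $\psi$ be smooth, nondecreasing and constant on $[\beta_*,\infty)$. Here $\beta_*<\beta_c$, and for bosons $F_{\beta_*}\le n$. Put
$$\mathcal H_\psi=\int_\Omega\int_F^f\psi(b(p,\xi))\,\mathrm d\xi\,\mathrm dz .$$
On $\{b\le\beta_*\}$ we have $J=M(1+\kappa f)^2\nabla_pb$. Testing (4) with $\psi(b(p,\xi))\zeta(p/R)$ and letting $R\to\infty$ gives
$$\mathcal H_\psi(t)+\int_s^t\!\!\int\psi'(b)M(1+\kappa f)^2|\nabla_pb|^2\le\mathcal H_\psi(s).\tag{9}$$
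To remove the cutoff, write $\psi(b)\nabla_pf=\nabla_p\int_0^f\psi(b(p,\xi))\,\mathrm d\xi+O(|p|f)$ and integrate by parts. The error is $O\big(\int_s^t\int_{|p|>R}f\big)$.

*Proof of Theorem 2.* Comparison gives $f\le F_{\beta_+}$, so the solution is global. For $0\le\xi\le F_{\beta_+}$ and $0\le\beta\le\beta_+$ we have $1+\kappa\xi\asymp1$, $\partial_\xi b\asymp1/M$ and $\partial_\beta F_\beta\asymp M$.

Choose $\psi(b)=b-\beta_\infty$ on $[0,\beta_+]$. Then $\mathcal H_\psi\asymp\|w\|_M^2$, and its dissipation controls $D=\int M|\nabla_pb|^2$. This choice of entropy is what removes the need for a lower bound.

Let $\rho,j,I,\Pi$ be the integrals in $p$ of $f$, $pf$, $J$ and $p\otimes J$. Let $\bar b(t,x)$ be the Gaussian mean of $b$. The Gaussian Poincaré inequality gives $\|f-F_{\bar b}\|_M^2\le CD$. Also $|\int(F_{\bar b}-F)\,\mathrm dp|\asymp|\bar b-\beta_\infty|$. Hence
$$\|j\|_2^2+\|I\|_2^2+\|\Pi\|_2^2\le CD,\qquad \|w\|_M^2\le C\big(D+\|\rho-m\|_2^2\big).$$
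Since $p\,h(f)=J-\nabla_pf$, the moment equations are
$$\partial_t\rho+\operatorname{div}I=0,\qquad \partial_tj+\nabla\rho+\operatorname{div}\Pi=-I .$$

As in [13, 1], let $-\Delta\phi=\rho-m$. Computing on each Fourier mode and summing gives
$$\frac{\mathrm d}{\mathrm dt}\int j\cdot\nabla\phi=-\|\rho-m\|_2^2+\int\big(\Pi:\nabla^2\phi-I\cdot\nabla\phi+j\cdot\nabla\Delta^{-1}\operatorname{div}I\big)\le-\tfrac12\|\rho-m\|_2^2+CD .$$
For small $\varepsilon$, the functional $\mathcal E=\mathcal H_\psi+\varepsilon\int j\cdot\nabla\phi$ is equivalent to $\|w\|_M^2$ and satisfies $\mathcal E(t)+c\int_s^t\mathcal E\le\mathcal E(s)$ for all $s<t$. So $\mathcal E$ is nonincreasing and $(1+c)\mathcal E(s+1)\le\mathcal E(s)$. ∎

## 4. A level-set estimate, uniform in momentum

**A linear propagator.** Let $\ell>0$ and $0<\tau\le\min(1,1/\ell)$. Let $\gamma:[0,\tau]\to[2\ell,14\ell]$ be continuous, and put $s(\sigma)=\int_0^\sigma\gamma$. Set $U(\tau)u(z)=\mathbb E\,u(Z_\tau)$, where
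$$\mathrm dZ=-\gamma V(Z)\,\mathrm d\sigma+\sqrt2\,(0,\mathrm dB),\qquad Z_0=z,$$
and $B$ is a Brownian motion. Then $\partial_\tau U=U(\Delta_p-\gamma(\tau)V\cdot\nabla)$. Solving the linear equation for $Z$ gives
$$U(\tau)u(z)=\int_{\mathbb R^{2d}}\Gamma(z')\,u(\Phi_{s(\tau)}z+z')\,\mathrm dz',\qquad \Phi_s(x,p)=(x+(1-e^s)p,\ e^sp).$$

In the variables $\big((x'+p')/\tau^{1/2},\ x'/(\ell\tau^{3/2})\big)$, the kernel $\Gamma$ is a centred Gaussian with covariance $\Sigma\otimes\mathrm{Id}$, where
$$\Sigma=2\int_0^1\begin{pmatrix}1&-g\\-g&g^2\end{pmatrix}\mathrm dr,\qquad g(r)=\frac{e^{s(\tau)-s(r\tau)}-1}{\ell\tau}.$$
We have $0\le g\le C$ and $g'\le-2$, so $\det\Sigma=4\operatorname{Var}g\ge4/3$. Thus $\Sigma$ stays in a compact set of positive definite matrices. Consequently $\Gamma$ and its first derivatives with respect to $\Sigma$ are bounded by $C\bar\Gamma$, where
$$\bar\Gamma=(\ell\tau^2)^{-d}\exp\Big(-c\frac{|x'+p'|^2}{\tau}-c\frac{|x'|^2}{\ell^2\tau^3}\Big).$$

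The operator obtained by replacing $\Gamma$ with $\bar\Gamma$ is bounded for $\|\cdot\|_{1,k}$, uniformly in $\ell,\tau,\gamma$. For $u\ge0$ we also have
$$\|U(\tau)u\|_\infty\le C(\ell\tau)^{-d}\tau^{-d/2}\|\mathcal Yu\|_\infty,\tag{10}$$
$$U(\tau)u(z)\le C_{\ell,\tau}\int_\Omega e^{-c|p'-e^{s(\tau)}p|^2}u(z')\,\mathrm dz'.\tag{11}$$
For (10), drop the second Gaussian factor and integrate first at fixed $x'+p'$. For (11), periodize in $x'$.

**Averaging over moving levels.** Take $\ell=1/16$ for fermions, and $1\le\ell\le n/4$ for bosons. On $(\ell,4\ell)$ we then have $h''=2\kappa$ and $2\ell\le h'\le14\ell$. For $\alpha\in(1,2)^2$ put
$$\xi_\alpha(\sigma)=\ell\big(\alpha_1+\alpha_2\sqrt{\ell\sigma}\big).$$
Let $U_\alpha$ and $s_\alpha$ correspond to $\gamma=h'(\xi_\alpha)$. Fix a probability density $\varrho\in C_c^\infty((1,2)^2)$ and define
$$\mathcal A_\tau X(t)=\int\varrho(\alpha)\,U_\alpha(\tau)\big[X(t-\tau,\cdot,\xi_\alpha(\tau))\big]\,\mathrm d\alpha .$$
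Note that $\mathcal A_0\chi=1$ on $\{f>2\ell\}$. This construction adapts mollification along kinetic trajectories [14], with the level $\xi$ acting as an additional velocity.

**Lemma 7.** Let $k\ge0$, and let $X$ be bounded on $Q=(t_0,t_1)\times\Omega\times(\ell,4\ell)$. Suppose $\mathcal KX=\sigma_0+\partial_\xi\sigma_1$ and $\partial_\xi X=\sigma_2$, for measures with $\|\sigma_i\|:=\int_Q\langle p\rangle^k\,\mathrm d|\sigma_i|<\infty$. Then, for $0<\varepsilon\le1/16$,
$$\int_{t_0+\varepsilon/\ell}^{t_1}\|\mathcal A_{\varepsilon/\ell}X-\mathcal A_0X\|_{1,k}\,\mathrm dt\le C_{d,k}\sqrt\varepsilon\,\big(\ell^{-2}\|\sigma_0\|+\ell^{-3}\|\sigma_1\|+\|\sigma_2\|\big).$$

*Proof.* For $\tau>0$,
$$\partial_\tau\mathcal A_\tau X=\int\varrho\,U_\alpha(\tau)\big[\dot\xi_\alpha\sigma_2-\sigma_0-\partial_\xi\sigma_1\big](t-\tau,\cdot,\xi_\alpha(\tau))\,\mathrm d\alpha .$$
This holds in distributions. Indeed, pair it with a test function in $(t,z)$ and substitute $\xi=\xi_\alpha(\tau)$ for $\alpha_1$, so that $\mathrm d\alpha_1=\mathrm d\xi/\ell$. Then $X$ is paired with a smooth function that has compact support in $(t,\xi)$ and Gaussian decay in $p$. The same formula shows that $\mathcal A_\tau X\to\mathcal A_0X$ in distributions as $\tau\to0$.

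To treat $\partial_\xi\sigma_1$, use the vector field
$$\mathcal D=\ell^{-1}\big(-2\partial_{\alpha_1}+3(\ell\tau)^{-1/2}\partial_{\alpha_2}\big),\qquad \mathcal D\xi_\alpha(\sigma)=-2+3\sqrt{\sigma/\tau}.$$
It satisfies $\mathcal D\xi_\alpha(\tau)=1$, $\mathcal Ds_\alpha(\tau)=0$ and $|\mathcal Dg|\le C/\ell$. So $\mathcal D$ does not act on $\Phi_{s_\alpha(\tau)}$, which would cost a factor $|p|$. Moreover $|\mathcal D\Gamma|\le C\ell^{-1}\bar\Gamma$.

Integrate by parts in $\alpha$. Using $|\mathcal D\varrho|\le C\ell^{-1}(\ell\tau)^{-1/2}$ and $|\dot\xi_\alpha|\le\ell^2(\ell\tau)^{-1/2}$, we obtain
$$\int\|\partial_\tau\mathcal A_\tau X\|_{1,k}\,\mathrm dt\le\frac C\ell\Big(\|\sigma_0\|+(\ell\tau)^{-1/2}\big(\ell^{-1}\|\sigma_1\|+\ell^2\|\sigma_2\|\big)\Big).$$
Now integrate over $0<\tau<\varepsilon/\ell$. ∎

We also need a bound on $\mathfrak m$. Take $\eta$ vanishing on $(-\infty,\ell/2]$, with $1_{[\ell,4\ell]}\le\eta''\le1_{[\ell/2,5\ell]}$, and take $q(0)=0$. Since $(h\eta'-q)'=h\eta''$, testing (5) with a weight $\varphi(p)\ge0$ gives
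$$\int_Q\varphi\,\mathrm d\mathfrak m\le5\ell\int\varphi\,(f(t_0)-\ell/2)_++\int_{t_0}^{t_1}\!\!\int_{\{f>\ell/2\}}\big(C\ell^3\varphi+\eta(f)\Delta\varphi-q(f)\,p\cdot\nabla\varphi\big).\tag{12}$$

## 5. Moments

**Proposition 8.** There are $C_1\ge1$ and $c>0$, depending only on $\kappa,d,k,m$, such that
$$N(t)\le C_1\big(e^{-ct}N(0)+\delta(0)\big).$$

*Proof.* For bosons $a\ge1$, and the claim follows from (7) applied to $w_\pm$ with $\varphi=\langle p\rangle^k$.

For fermions $a=1-f-F\in[-1,1]$, so $N'\le CN$. Choose $R_0$ with $F\le1/64$ for $|p|\ge R_0$. In that region $a\ge1/2$ wherever $f\le1/4$. For large $R$, (7) therefore gives
$$N'\le-cN+C_R\,\delta(0)+C\int_{\{f>1/4,\ |p|>R\}}\langle p\rangle^k,\tag{13}$$
with $c,C$ independent of $R$. We must absorb the last term.

Let $\zeta(p)\in[0,1]$ be smooth, zero for $|p|\le R_0+1$ and one for $|p|\ge R_0+2$. Apply Lemma 7 on $(0,T)$ to $X=\zeta\chi$, with $\ell=1/16$. Here
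$$\sigma_0=d\,\zeta h\nu-(h'p\cdot\nabla\zeta+\Delta\zeta)\chi-2\nabla\zeta\cdot\nabla_pf\,\nu,\qquad\sigma_1=\zeta\mathfrak m,\qquad\sigma_2=-\zeta\nu .$$
We have $2|\nabla_pf|\nu\le\nu+\mathfrak m$, and $1_{f>1/32}\le64|w|$ for $|p|\ge R_0$. Use (12) with a weight that vanishes for $|p|\le R_0$ and equals $\langle p\rangle^k$ for $|p|\ge R_0+1$. This gives
$$\sum_i\|\sigma_i\|\le C\Big(N(0)+\int_0^TN\Big).$$

Next let $\tau=\varepsilon/\ell$. The function $s_\alpha(\tau)\ge0$ is affine in $\alpha_1$ with slope $-2\varepsilon$. Hence
$$\int_1^2e^{-c|p'-e^{s_\alpha(\tau)}p|^2}\,\mathrm d\alpha_1\le\frac{C_\varepsilon}{|p|}.$$
Since $X\le16f$, (11) gives $\mathcal A_\tau X\le C_\varepsilon m/|p|$. This is at most $1/2$ for $|p|>R_\varepsilon$, if $R_\varepsilon\ge R_0+2$ is large enough. On the other hand, $\mathcal A_0X=1$ on $\{f>1/4,\ |p|>R_\varepsilon\}$. Lemma 7 yields
$$\int_1^T\!\!\int_{\{f>1/4,\ |p|>R_\varepsilon\}}\langle p\rangle^k\le C\sqrt\varepsilon\Big(N(0)+\int_0^TN\Big).$$

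Fix $\varepsilon$ small, integrate (13) over $(1,T)$, and use $N\le CN(0)$ on $[0,1]$. We get, for all $T\ge0$,
$$N(T)+c\int_0^TN\le CN(0)+CT\delta(0).$$
Starting from time $s$ instead gives $N(T)\le CN(s)+CT\delta(0)$. Averaging over $s\in(0,T)$,
$$N(T)\le CT^{-1}N(0)+C(1+T)\delta(0).$$
Fix $T$ with $C/T\le1/2$ and iterate. ∎

## 6. Control of bosonic concentration

In this section $\kappa=1$ and $\delta=\delta(0)$.

**Proposition 9.** Given $A>0$, there are $K\ge\|F\|_\infty$, $\delta_0>0$ and $n_0$ with the following property. Suppose $n\ge n_0$ and $N(0)\le A\delta$. If $d\le3$, suppose also that $\delta\le\delta_0$. If $d\ge4$, suppose instead that $f\le n$ for $t\le3$. Then
$$\int_2^3\!\!\int(f-K)_+\le\frac{\delta}{16}.$$

*Proof.* We always take $n_0\ge K$.

**Step 1: values above $n$.** Put $u=\max(f,n)$ and $\gamma=2n+1$. Since $h_n$ is affine above $n$, (5) gives
$$\partial_tu+\gamma V\cdot\nabla u-\Delta_pu\le d\,\gamma u .$$
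So $u(t)\le e^dU(1/\gamma)\,u(t-1/\gamma)$. Now use $u\le n+w_+$, estimate (10) with $\ell=n$, and (8). This gives
$$\|f(t)\|_\infty\le C(n+n^{d/2}\delta)\qquad(t\ge2).\tag{14}$$

**Step 2: $d\le2$.** Let $\Lambda(\ell,s)$ be the measure of $\{f>\ell\}$ in $(s,3)\times\Omega$. Let $\ell_0=1+4\|F\|_\infty$, $\ell_0\le\ell\le n/4$ and $1\le s\le2$. Then $1_{f>\ell/2}\le4w_+/\ell$. By (10) and (8), for $t>s+\varepsilon/\ell$,
$$\mathcal A_{\varepsilon/\ell}\chi\le C_\varepsilon\ell^{d/2-1}\delta\le\tfrac12,$$
provided $\delta\le\delta_0(\varepsilon)$. Lemma 7 with $X=\chi$ and weight exponent $0$, together with (12) for $\varphi=1$, gives
$$\Lambda(2\ell,s+\varepsilon/\ell)\le C_*\sqrt\varepsilon\,\big(\Lambda(\ell/2,s)+\delta\ell^{-2}\big).$$

Fix $\varepsilon$ with $C_*\sqrt\varepsilon\le1/32$. Put $\ell_j=4^j\ell_0$, $s_0=1$ and $s_{j+1}=s_j+\varepsilon/\ell_j\le2$. Induction gives $\Lambda(\ell_j/2,s_j)\le8\delta\,16^{-j}$ as long as $\ell_j\le n$. Therefore $\Lambda(\ell,2)\le C\delta\ell^{-2}$ for $\ell_0\le\ell\le n$.

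By (14), $f\le Cn$ for $t\ge2$. Integrating over levels gives $\int_2^3\int(f-K)_+\le C\delta(K^{-1}+n^{-1})$, which proves the claim for large $K$.

**Step 3: $d\ge3$, localization.** Convexity of $h_n$ gives $a\ge h_n(f)/f\ge\min(f,n)$ on $\{w>0\}$. By (7) with $\varphi=|p|^2/\langle p\rangle^2$,
$$\int_0^3\!\!\int\min(f,n)\,|p|^2\langle p\rangle^{-4}w_+\le C\delta .$$
Proposition 8 gives $\int_{|p|>R}w_+\le2C_1AR^{-k}\delta$. Choose $R$ large, and then $L$ large. The integral of $w_+$ over the part of $(2,3)\times\Omega$ outside
$$\mathcal G=\{\min(f,n)\,|p|^2\le L^2\}$$
is then at most $\delta/32$.

Put $E_\ell=\{2<t<3,\ f>\ell,\ |p|\le L\ell^{-1/2}\}$. Then
$$\int_2^3\!\!\int1_{\mathcal G}\,(f-K)_+\le\int_K^n|E_\ell|\,\mathrm d\ell+|E_n|\sup_{2<t<3}\|(f-n)_+\|_\infty .\tag{15}$$

**Step 4: $d\ge3$, the size of $E_\ell$.** Let $r_j=2^{-j}$ and $B_j=\{|p|\le Lr_j\}$. Fix $j_0$ with $1-4r_{j_0}^2>\beta_\infty$, and consider $j\ge j_0$ with $r_j^{-2}\le n$.

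Let $\psi_j$ be smooth and nondecreasing, zero below $1-4r_j^2$ and one above $1-r_j^2$, with $\psi_j'\le Cr_j^{-2}$. Put $u_j=\psi_j(b)$. Then $u_{j+1}\le u_j$ and $0\le\mathcal H_{\psi_j}\le\delta$.

At points of $B_{j-1}$ where $\psi_j'(b)\ne0$, we have $(1+f)^{-1}=1-bM\le C_Lr_j^2$. So (9) gives
$$\int_2^3\!\!\int_{\mathbb T^d\times B_{j-1}}|\nabla_pu_j|^2\le C_Lr_j^2\,\delta .$$
Let $\|\cdot\|_{(j)}$ be the $L^2$ norm for the normalized measure on $(2,3)\times\mathbb T^d\times B_j$. Compare $u_j$ with its $p$-mean over $B_{j-1}$. Poincaré's inequality gives, for $j>j_0$,
$$\|u_j\|_{(j)}\le\|u_{j-1}\|_{(j-1)}+C_L\sqrt\delta\;r_j^{(4-d)/2}.$$
Also $\|u_{j_0}\|_{(j_0)}^2\le C_L\delta$, because $w\ge c_L$ at points of $B_{j_0}$ where $u_{j_0}\ne0$. Summing,
$$\|u_j\|_{(j)}^2\le C_L\,\delta\,r_j^{3-d}.$$

If $r_j^{-2}\le\ell<4r_j^{-2}$, then $p\in B_j$ and $u_j=1$ on $E_\ell$. Hence $|E_\ell|\le C_L\delta\,\ell^{-3/2}$ for $r_{j_0}^{-2}\le\ell\le n$.

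The first term on the right of (15) is therefore at most $C_L\delta K^{-1/2}$. For $d\ge4$ the second term vanishes. For $d=3$ it is at most $C_L\delta(n^{-1/2}+\delta)$, by (14). Choose $K,n_0$ large and $\delta_0$ small. ∎

## 7. Strict contraction and proof of Theorem 1

Fix $\beta_+\in(\beta_\infty,\beta_c)$. Choose $R_0\ge2d+1$ such that $F_{\beta_+}\le1/100$ and $|p||\nabla F|\le1/100$ for $|p|\ge R_0-1$. Let
$$O=\{R_0\le|p|\le R_0+1\},\qquad O'=\{R_0-1<|p|<R_0+2\}.$$
In the next two lemmas, $g$ is a solution of mass $m$ with $0\le g\le F_{\beta_+}$, and $\delta=\|g(0)-F\|_1$.

**Lemma 10.** There is $q>1$ such that, for all $\alpha>0$,
$$\big|\{1<t<2,\ p\in O,\ |g-F|>2\alpha\}\big|\le C(\delta/\alpha)^q .$$

*Proof.* Allow $\alpha$ of either sign. Put $u=(g-F)/\alpha$ and $\omega=\delta/|\alpha|$. It suffices to bound the measure of $\{u>2\}$ when $|\alpha|\le1/100$.

Substitute $\xi=F+\alpha s$ in (4). For $X=1_{s<u}$ and $\tilde\nu=-\partial_sX$ we get
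$$\partial_tX+v\cdot\nabla_xX=\operatorname{div}_p(\tilde J\tilde\nu)+\partial_s\big(\tilde J\cdot\nabla_pu\,\tilde\nu+\tilde{\mathfrak m}_0\big).$$
Here $\tilde{\mathfrak m}_0\ge0$, $v=(1+2\kappa F+2\kappa\alpha s)p$, and $\tilde J=\nabla_pu+a\,p\,u$ with $a$ bounded.

Let $\zeta(p)\ge0$ be smooth, compactly supported and equal to one on $O'$. Let $\eta$ vanish on $(-\infty,1/2]$, with $1_{[1,2]}\le\eta''\le1_{[1/2,3]}$. Testing with $\zeta(p)\eta'(s)$ gives
$$\frac{\mathrm d}{\mathrm dt}\int\zeta\eta(u)+\frac12\int\zeta\eta''(u)|\nabla_pu|^2+\int\zeta\eta''\,\mathrm d\tilde{\mathfrak m}_0\le C\int|u|\le C\omega .$$
Consequently, on $(0,3)\times\mathbb T^d\times O'\times(1,2)$, the measures $X$, $\nabla_{p,s}X$, $\tilde J\tilde\nu$ and $\tilde J\cdot\nabla_pu\,\tilde\nu+\tilde{\mathfrak m}_0$ all have mass at most $C\omega$.

On this set, $(p,s)\mapsto(v,s)$ is a diffeomorphism with bounds uniform in $\alpha$. Let $G$ be $X$ times a smooth cutoff supported in this set and equal to one on $[1,2]\times\mathbb T^d\times O\times[5/4,7/4]$. In the new variables,
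$$(\partial_t+v\cdot\nabla_x-\Delta_v-\partial_s^2)G=\operatorname{div}_{v,s}\mu_1+\mu_0,$$
where $\mu_0,\mu_1$ are measures of mass at most $C\omega$. The added Laplacian is accounted for by including $-\nabla_{v,s}G$ in $\mu_1$.

As in [15], we now use the fundamental solution. It is the product of the periodized Kolmogorov kernel and a one-dimensional heat kernel. At time $\tau\le3$, this kernel and its first derivatives in the source variables $(v',s')$ have $L^q$ norm at most
$$C\tau^{-1/2-(2d+1/2)(1-1/q)}.$$
For $q>1$ close to $1$ this function lies in $L^q(0,3)$. Minkowski's inequality gives $\|G\|_q\le C\omega$, and the claim follows. ∎

**Lemma 11.** For each $R$ there are $T,\delta_1>0$ such that, if $g(0)=F$ for $|p|>R$ and $\delta\le\delta_1$, then $\|g(T)-F\|_1\le\delta/2$.

*Proof.* Let $L$ be large, and let $L\delta_1<\min(\beta_\infty,\beta_+-\beta_\infty)$. Put $F^\pm=F_{\beta_\infty\pm L\delta}$, so that $|F^\pm-F|\asymp L\delta M$. Put
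$$e=(g-F^+)_++(F^--g)_+ .$$
Lemma 10, translated in time and integrated over levels, gives
$$\int_j^{j+1}\!\!\int_{\mathbb T^d\times O}e\le CL^{1-q}\delta\qquad(j\ge1).$$

Both parts of $e$ satisfy (7), with $|a|\le a_0(\beta_+)$ and with $a\ge1/2$ for $|p|\ge R_0$. Take
$$\varphi=|p|^2+C'\zeta(p)\big(e^{\gamma(R_0+1)}-e^{\gamma p_1}\big),\qquad\gamma=a_0R_0+1,$$
where $\zeta\ge0$ is one for $|p|\le R_0$ and zero for $|p|\ge R_0+1$. For large $C'$ we have $\Delta\varphi-a\,p\cdot\nabla\varphi\le-1+C1_O$. Since $\|e\|_1$ is nonincreasing,
$$T_1\|e(T_1)\|_1\le\int_0^{T_1}\|e\|_1\le C_R\delta+CT_1L^{1-q}\delta .$$
Fix $T_1$ and $L$ so large that $\|e(T_1)\|_1\le\delta/8$.

Let $\tilde g_0$ be $g(T_1)$ truncated between $F^-$ and $F^+$, and let $\tilde F$ be the equilibrium with the mass of $\tilde g_0$. Equilibria are ordered, so $F^-\le\tilde F\le F^+$ and $\|\tilde F-F\|_1\le\delta/8$. In particular $\|\tilde g_0-\tilde F\|_M\le CL\delta$. Contraction and Theorem 2 give
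$$\|g(T_1+t)-F\|_1\le\delta/4+CLe^{-\lambda t}\delta .$$
Take $t$ large. ∎

We return to general $f$, using an idea from the $L^1$ stability theory of viscous shocks [16]. Suppose $g_0$ lies pointwise between $F$ and $f_0$. Then $\|f_0-g_0\|_1=\delta(0)-\|g_0-F\|_1$, so contraction gives
$$\delta(t)\le\delta(0)-\|g_0-F\|_1+\|g(t)-F\|_1 .\tag{16}$$

**Proposition 12.** For each $A$ there are $T\ge3$ and $\theta\in(0,1)$ such that $N(0)\le A\delta(0)$ implies $\delta(T)\le(1-\theta)\delta(0)$. For bosons we assume $n\ge n_0(A)$ and, if $d\ge4$, that $f\le n$ on $[0,T]$.

*Proof.* Write $\delta=\delta(0)>0$ and $w_0=w(0)$. Suppose first that, for some fixed $K$,
$$\int(|w_0|-K)_+\le\delta/8.\tag{17}$$
Choose $R$ with $AR^{-k}\le1/8$. The functions $v_\pm=\min((w_0)_\pm,K)\,1_{|p|\le R}$ then have mass at least $\delta/4$. For $0<\vartheta\le1$ set
$$g_0=F+\frac{\vartheta\delta}4\Big(\frac{v_+}{\|v_+\|_1}-\frac{v_-}{\|v_-\|_1}\Big).$$
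This function has mass $m$ and lies between $F$ and $f_0$. It satisfies $\|g_0-F\|_1=\vartheta\delta/2\le\vartheta m$ and $g_0\le F+\vartheta K1_{|p|\le R}$. For small $\vartheta=\vartheta(K,R)$, Lemma 11 applies. Then (16) gives $\delta(T)\le(1-\vartheta/4)\delta$.

For fermions (17) holds with $K=1$, and the proof is complete.

For bosons, suppose that Proposition 9 applies. Then $\int(|w(t_0)|-K)_+\le\delta/16$ for some $t_0\in(2,3)$. If $\delta(t_0)\le\delta/2$, we are done. Otherwise (17) holds at time $t_0$, and $N(t_0)\le4C_1A\,\delta(t_0)$. So the first part applies from time $t_0$.

It remains to remove the condition $\delta\le\delta_0$ when $d\le3$. Apply what we have proved to $g_0=F+\vartheta_0w_0$, where $\vartheta_0=\min(1,\delta_0/2m)$, and use (16). This only multiplies $\theta$ by $\vartheta_0$. ∎

*Proof of Theorem 1.* Let $f_0$ be bounded, with $N(0)<\infty$. Proposition 8 gives $N(t)\le2C_1N(0)$. As long as $\delta(t)>N(0)/(4C_1)$, Proposition 12 applies from time $t$ with $A=8C_1^2$. After a fixed number of steps we therefore reach a time $T_1$, independent of $f_0$, with $\delta(T_1)\le N(0)/(4C_1)$.

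Proposition 8, applied from time $T_1$, gives
$$N(T_1+T_2)\le\big(2C_1^2e^{-cT_2}+\tfrac14\big)N(0)\le\tfrac12N(0)$$
for a fixed large $T_2$. Iteration proves (2).

This proves (a), and (c) for bounded data. It also proves (d), on choosing $n$ above the supremum of $f$ on $[0,t]$. For unbounded data in (c), approximate in $\|\cdot\|_{1,k}$ by bounded data of the same mass, and use contraction and Fatou's lemma. Lower semicontinuity as $n\to\infty$ gives (b) and the statement about limit measures. ∎

## 8. Proofs of the remaining results

*Proof of Corollary 3.* Approximate $f_0$ in $L^1$ by bounded admissible data with compact support. The $L^1$ distance between two equilibria is the difference of their masses. So contraction and Theorem 1 give convergence in $L^1$.

The relative entropy is the integral of
$$f\log\frac fF-\kappa(1+\kappa f)\log\frac{1+\kappa f}{1+\kappa F}.$$
This expression is convex in $f$, vanishes at $f=F$, and is at most $CF$ at $f=0$. For fermions it is at most $C\langle p\rangle^2(1-F)$ at $f=1$. For bosons its derivative $\log(b/\beta_\infty)$ is at most $C\langle p\rangle^2$. In both cases it is bounded by $C\langle p\rangle^2|f-F|$, so (2) with $k=2$ gives exponential decay.

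For fermions, Theorem 1 shows that a finite moment is sufficient for exponential convergence. Conversely, suppose $\|f(t)-F\|_1\le Ce^{-\lambda t}$. For $R\ge1$ put $r=Re^{-t}$ and $\varphi=|p|^2/(r^2+|p|^2)$. Then
$$\partial_t\varphi=p\cdot\nabla\varphi\ge0,\qquad\Delta\varphi\ge-8r^{-2}\varphi.$$
Since $h(f)\le f$, it follows that $\frac{\mathrm d}{\mathrm dt}\int\varphi f\ge-8r^{-2}\int\varphi f$. At $t=\frac12\log R$ this yields
$$\frac12\int_{|p|>R}f_0\le e^4\int\frac{|p|^2}{R+|p|^2}f(t)\le C\big(R^{-1}+R^{-\lambda/2}\big).$$
Thus $\|f_0\|_{1,k}<\infty$ for $k<\min(1,\lambda/2)$. ∎

*Proof of Theorem 4.* We use the inequality
$$|p|^2(1+2F_1)=|p|^2\coth(|p|^2/4)\ge\max(4,|p|^2).\tag{18}$$
For $\beta<1$ put $e_\beta=(f-F_\beta)_+$. For large $n$, convexity of $h_n$ gives $a\ge1+2F_\beta$ on $\{e_\beta>0\}$.

**Convergence.** By contraction we may assume that $f_0$ is bounded and compactly supported. Let $f=S^n_tf_0$. Compare it with the solution whose datum is $(\|F_\beta\|_1/m)f_0\le f_0$. Theorem 1(c) shows that $\|(F_\beta-f)_+\|_1\to0$ as $t,n\to\infty$.

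Let $\varphi=|p|^{5/2}$. By Dini's theorem, $\varepsilon_\beta=5\sup\varphi\,(F_1-F_\beta)$ tends to $0$ as $\beta\uparrow1$. By (18), on $\{e_\beta>0\}$,
$$\Delta\varphi-a\,p\cdot\nabla\varphi\le\tfrac52|p|^{1/2}\Big(\tfrac72-|p|^2(1+2F_1)\Big)+\varepsilon_\beta\le-\tfrac5{16}\varphi+\varepsilon_\beta .$$
So (7) gives $\int\varphi\,e_\beta\le Ce^{-5t/16}+4m\varepsilon_\beta$. In particular the family $S^n_tf_0$, for large $n$, is tight.

Let $\mu$ be a narrow limit along a sequence with $t,n\to\infty$. For every $\beta<1$ we have $\mu\ge F_\beta$ and $\int\varphi\,\mathrm d(\mu-F_\beta)\le4m\varepsilon_\beta$. Letting $\beta\uparrow1$ gives $\mu=F_1+\mu_c(\mathrm dx)\otimes\delta_{p=0}$ for some measure $\mu_c\ge0$. Finally $\mathcal Yf(t)=e^{t\Delta}\mathcal Yf_0\to m$, which forces $\mu_c=(m-m_c)\,\mathrm dx$.

**Blow-up.** Let $m>m_c$ and suppose $T^*=\infty$. By comparison, we may replace $f_0$ by a smaller, compactly supported datum whose mass $m$ is still supercritical.

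Apply (7) to $e_\beta$ with $\varphi=|p|^2$, and let $\beta\uparrow1$. Dominated convergence applies because $|p|^2F_\beta\le2$. By (18),
$$\frac{\mathrm d}{\mathrm dt}\int|p|^2(f-F_1)_+\le(6-8)\int(f-F_1)_+\le-2(m-m_c).$$
A finite nonnegative quantity cannot satisfy this for all time. Hence $T^*<\infty$. ∎
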